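\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}
\newtheorem{clm}{Claim}
\newtheorem{cly}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\MM}{\mathbb M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\gm}{\mathfrak m}
\newcommand{\bD}{\mathbf D}
\newcommand{\ii}{\mathrm i}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Def}{Def}
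\DeclareMathOperator{\Kur}{Kur}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\PGL}{PGL}

\title{Non-algebraic Kuranishi spaces\\ via simultaneous deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Kuranishi space of a compact complex manifold need not be algebraic. Up to a smooth factor, every analytic germ cut out by exponential polynomials with integer coefficients is a Kuranishi space. This includes Whitney's non-algebraic hypersurface and the curve $uv(v-u)(v-\pi u)=0$, and answers a question of Vakil. Our method encodes the equations in the simultaneous deformations of a diagram of manifolds and maps, and then encodes the diagram in a single manifold.
\end{abstract}

\section*{Introduction}

The local moduli of a structure are usually described by the Maurer-Cartan equation of a differential graded Lie algebra or of an $L_\infty$-algebra. For finite dimensional Lie algebras, their morphisms and their subalgebras, this is a polynomial equation in finitely many unknowns, even when several objects are deformed at once. Explicit models are given in \cite{FMY} and \cite{FZ}. For a compact complex manifold $X$ the relevant algebra is the Kodaira-Spencer algebra, which is infinite dimensional. Kuranishi \cite{Ku} reduced its Maurer-Cartan equation to finitely many unknowns, at the price of replacing polynomials by convergent power series. The result is an analytic germ $\Kur(X)$, and one would like to know whether the power series are really needed.\\

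The examples of singular Kuranishi spaces known to us are algebraic, see for instance \cite{Gh} and \cite{Ro}. Vakil \cite{Va} proved that, up to smooth factors, every singularity of finite type over $\ZZ$ occurs. He observed that the plane curve
\begin{equation}\label{eq:pi}
uv(v-u)(v-\pi u)=0
\end{equation}
is not such a singularity. He asked whether it is the singularity type of the deformation space of a compact complex manifold, what happens for other transcendental numbers, and more generally whether there are deformation spaces not equivalent to one of finite type over $\ZZ$.\\

In this paper we prove that \emph{every germ defined by equations in $\ZZ[x_1,\dots,x_n,e^{x_1},\dots,e^{x_n}]$ is, up to a smooth factor, the Kuranishi space of a compact complex manifold} (Thm.~\ref{thm:main}). In particular the curve \eqref{eq:pi} occurs. So does a germ of Whitney \cite{Wh} which is not algebraic even over $\CC$; we know of no earlier Kuranishi space with this property. It follows that the Kodaira-Spencer algebra has in general no finite polynomial model of the kind found in \cite{FZ}. We also show that $\pi$ can be replaced in \eqref{eq:pi} by only countably many numbers. Our examples are built from a non-K\"ahler threefold, and we do not settle the corresponding question for K\"ahler or projective manifolds.

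The proof uses several older ideas. Blowing up a submanifold records its deformations, by work of Horikawa \cite{Ho}. Vakil applies this to plane configurations, and Voisin \cite{Vo} records endomorphisms of a torus by blowing up their graphs. The encoding of arithmetic by incidences goes back to von Staudt and underlies the universality theorems of Mn\"ev \cite{Mn} and Kapovich-Millson \cite{KM}. The threefold is due to Blanchard \cite{Bl}, and is the twistor space of a flat torus. The new point is that a flat bundle on this threefold displays both its monodromy and the logarithm of its monodromy as algebraic invariants of finitely many compact curves.\\

\noindent\textbf{Outline of the content of the paper.}

\noindent In \S\ref{sec:tool} we prove that the simultaneous deformations of any finite diagram of compact complex manifolds are, up to a smooth factor, the deformations of one manifold (Thm.~\ref{thm:tool}). In \S\ref{sec:appl} we construct diagrams for sums, products and the exponential function, deduce Thm.~\ref{thm:main}, and give its consequences.

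\section{Kuranishi spaces and simultaneous deformations}\label{sec:tool}

The main result of this section is Thm.~\ref{thm:tool}. We fix notation in \S\ref{sec:back}, study products and blow-ups in \S\ref{sec:prod}, and prove the theorem in \S\ref{sec:heart}.

\subsection{Background on deformation functors}\label{sec:back}

Manifolds and submanifolds are complex, compact and connected unless we say otherwise. Analytic germs need not be reduced. We write $T_M$ for the tangent sheaf of $M$ and $\cN_C$ for the normal bundle of a submanifold $C$.

The letter $A$ denotes a local Artin $\CC$-algebra with maximal ideal $\gm$, and $A\to A/I$ denotes an extension with $\gm I=0$. A deformation $M_A$ of $M$ is a complex space flat over $A$, together with an identification of its closed fibre with $M$. A deformation of a submanifold is a closed subspace flat over $A$. Products are taken over $A$, and a \emph{point} of $M_A$ is a section over $\Spec A$. By flatness, a morphism of deformations which is an isomorphism modulo $\gm$ is an isomorphism. In particular, an inclusion between two deformations of the same submanifold is an equality.

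A morphism of functors $\mathcal F\to\mathcal F'$ is \emph{smooth} if every map
$$\mathcal F(A)\to \mathcal F(A/I)\times_{\mathcal F'(A/I)}\mathcal F'(A)$$
is onto. A smooth morphism is onto for every $A$. For a germ $Z$ we denote by $\widehat Z$ the functor of its $A$-points. We use the following standard facts, see \cite{Ma}, \cite{Sch} and \cite{GM}.

\begin{itemize}
\item[(F1)] Consider a structure whose deformations are locally trivial, and let $\Theta$ be its sheaf of infinitesimal automorphisms. The obstruction to extending a deformation from $A/I$ to $A$ lies in $H^2(\Theta)\otimes I$, and $H^1(\Theta)\otimes I$ acts transitively on the extensions. A morphism of such problems which is bijective on $H^0$ and $H^1$ and injective on $H^2$ is an equivalence of the groupoids of deformations. A family over a smooth base with surjective Kodaira-Spencer map induces every deformation.
\item[(F2)] Let $C\subset M$ be a submanifold and fix $M_A$. The obstruction to extending a deformation of $C$ from $A/I$ to $A$ lies in $H^1(C,\cN_C)\otimes I$, and $H^0(C,\cN_C)\otimes I$ acts transitively on the extensions. Changing $M_A$ by $\theta\in H^1(M,T_M)\otimes I$ changes the obstruction by the image of $\theta$.
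\item[(F3)] The Kuranishi family gives a smooth morphism $\widehat{\Kur(X)}\to\Def(X)$. If there is a smooth morphism $\Def(X)\to\widehat Z$, the completed local ring of $\Kur(X)$ is therefore a power series ring over that of $Z$. By Artin's approximation theorem \cite{Ar}, we then have $\Kur(X)\cong Z\times(\CC^k,0)$ for some $k$.
\end{itemize}

\begin{df}
A \emph{diagram} $\bD$ consists of a finite quiver, a manifold $M_v$ for each vertex, a holomorphic map for each arrow, and a finite list of \emph{relations}. A relation is an equality between the composites along two parallel paths, where the empty path stands for the identity. A \emph{deformation} of $\bD$ is a deformation of all the manifolds and all the maps which satisfies the listed relations. We denote by $\Def(\bD)$ the functor of isomorphism classes of deformations.
\end{df}

The one-point manifold $\pt$ is allowed as a vertex. Equalities which happen to hold in $\bD$ but are not listed are not required to persist.

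\subsection{Products and blow-ups}\label{sec:prod}

\begin{lem}\label{lem:prod}
\begin{itemize}
\item[1)] If a morphism $\varphi\colon N_A\times N'_A\to M_A$ factors through $N$ modulo $\gm$, then it factors through $N_A$. In particular, a deformation of a constant map is constant.
\item[2)] Let $C\subset N$ and $C'\subset N'$ be submanifolds. Every deformation of $C\times C'$ in $N_A\times N'_A$ is the product of a deformation of $C$ and one of $C'$.
\item[3)] Let $\Pi=N_1\times\dots\times N_r$. For each $a$ choose a finite set $C_a\subset N_a$ such that the only vector field on $N_a$ vanishing on $C_a$ is zero. If a deformation $\Pi_A$ contains deformations of all the fibres $\pr_a^{-1}(c)$, $c\in C_a$, then it is a product of deformations of the $N_a$.
\end{itemize}
\end{lem}

\begin{proof}
In each case we assume the statement over $A/I$ and prove it over $A$.

1) Let $f\colon N\to M$ be the map induced modulo $\gm$, and choose a point $n'$ of $N'_A$. The morphisms $\varphi$ and $\varphi(\cdot,n')\circ\pr_N$ differ by an element of
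$$H^0(N\times N',\pr_N^*f^*T_M)\otimes I=H^0(N,f^*T_M)\otimes I.$$
This element vanishes on $N\times\{n'\}$, so it is zero.

2) By the K\"unneth formula, the map $H^i(\cN_C)\oplus H^i(\cN_{C'})\to H^i(\cN_{C\times C'})$ is bijective for $i=0$ and injective for $i=1$. Injectivity shows that both factors extend to $A$. Bijectivity shows that every extension of the product is a product.

3) The sum of the $H^2(N_a,T_{N_a})$ injects into $H^2(\Pi,T_\Pi)$, so all the factors extend to $A$. Then $\Pi_A$ is obtained from a product by a class $\sum_a(\theta_a+\theta'_a)$ with
$$\theta_a\in H^1(N_a,T_{N_a})\otimes I,\qquad \theta'_a\in H^0(N_a,T_{N_a})\otimes H^1(\Pi^a,\cO)\otimes I,$$
where $\Pi^a$ is the product of the factors other than $N_a$. Changing the extensions of the factors, we may assume that all $\theta_a$ vanish. By 2), the given deformation of $\pr_a^{-1}(c)$ is a fibre over $A/I$, so it extends in the product. By (F2), the obstruction to extending it in $\Pi_A$ is the value of $\theta'_a$ at $c$, in $T_cN_a\otimes H^1(\Pi^a,\cO)\otimes I$. These values all vanish, hence $\theta'_a=0$.
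\end{proof}

For a single centre, the next lemma is contained in \cite{Ho}.

\begin{lem}\label{lem:blow}
Let $\cS$ and $\cG$ be finite sets of submanifolds of a manifold $N$, all of codimension at least two. Assume that
\begin{itemize}
\item the members of $\cS$ are pairwise disjoint;
\item each $S\in\cS$ is strictly contained in at most two members of $\cG$, and is disjoint from the others;
\item any two members of $\cG$ intersect cleanly, in a union of members of $\cS$.
\end{itemize}
Let $X$ be obtained by blowing up the members of $\cS$, and then the strict transforms of the members of $\cG$. Blowing up identifies $\Def(X)$ with the functor of deformations of $(N,\cS,\cG)$ which preserve all inclusions $S\subset G$.
\end{lem}

\begin{proof}
Near a point of $S\subset G_1\cap G_2$ there are groups of coordinates $(s,a,b,c)$ such that
$$G_1=\{b=c=0\},\qquad G_2=\{a=c=0\},\qquad S=\{a=b=c=0\}.$$
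In a deformation, lift $b$ and $c$ to functions vanishing on $G_{1,A}$, and $a$ to functions vanishing on $G_{2,A}$. On $G_{2,A}$ the functions $b$ generate the ideal of $S_A$, while the functions $c$ lie in this ideal and vanish modulo $\gm$. Subtracting from $c$ a combination of the $b$ with coefficients in $\gm\cO$, we can make $c$ vanish on $G_{2,A}$ too. So the deformation is locally trivial. The same holds, more simply, at the other points of $N$.

The sheaf of infinitesimal automorphisms is the sheaf $\Theta$ of vector fields tangent to all members of $\cS$ and $\cG$. Such fields lift to $X$. By (F1) it suffices to show that the derived direct image of $T_X$ on $N$ is $\Theta$.

Let $q\colon N'\to N$ be the first blow-up and $D$ its exceptional divisor. The cokernel of $T_{N'}\to q^*T_N$ is the universal quotient bundle on $D$, whose derived direct image is $\bigoplus_S\cN_S$. Hence $Rq_*T_{N'}$ is the sheaf $\Theta_{\cS}$ of fields tangent to the members of $\cS$. The strict transforms $G'$ are smooth and pairwise disjoint. By the same argument, the derived direct image of $T_X$ on $N'$ is the kernel of the surjection $T_{N'}\to\bigoplus_G\cN_{G'}$.

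Now $\cN_{G'}=q^*\cN_G\otimes\cO(-D)$, so $Rq_*\cN_{G'}=\cI_G\cN_G$, where $\cI_G\subset\cO_G$ is the ideal of the members of $\cS$ lying in $G$. The map $\Theta_\cS\to\bigoplus_G\cI_G\cN_G$ has kernel $\Theta$, and it remains to see that it is onto. In the coordinates above, a section of $\cI_{G_1}\cN_{G_1}$ is a combination of $\partial_b$ and $\partial_c$ whose coefficients are functions of $(s,a)$ vanishing at $a=0$. The same formula defines a vector field on $N$ which vanishes along $G_2$. This proves surjectivity.
\end{proof}

\subsection{The main tool}\label{sec:heart}

We first treat submanifolds subject to inclusions. No assumption is made on the way they intersect.

\begin{prop}\label{prop:sub}
Let $\Gamma_1,\dots,\Gamma_r$ be submanifolds of a manifold $M$, and let $J$ be a set of pairs $(i,j)$ with $i\ne j$ and $\Gamma_i\subset\Gamma_j$. Denote by $\Def(M,\Gamma,J)$ the functor of deformations of $M$ and of the $\Gamma_i$ which preserve the inclusions listed in $J$. There are a manifold $X$ and a smooth morphism $\Def(X)\to\Def(M,\Gamma,J)$.
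\end{prop}

\begin{proof}
Put $n=2r+2$ and choose $r$ linearly independent lines $\ell_1,\dots,\ell_r$ in $\PP^n$. Let $U$ be the blow-up of $\PP^n$ at the $n+2$ points of a projective frame lying outside the span of these lines. Then $H^0(U,T_U)$, $H^1(U,T_U)$ and $H^1(U,\cO)$ vanish. By the K\"unneth formula and (F1), the assignment $M_A\mapsto M_A\times U$ is an equivalence between the deformations of $M$ and those of $M\times U$.

For each $\alpha=(i,j)\in J$ choose points $b_\alpha\in\ell_i$ and $b'_\alpha\in\ell_j$, all these points being distinct. Let $\ell_\alpha$ be the line joining them. By linear independence, the lines $\ell_\alpha$ are pairwise disjoint, and $\ell_\alpha$ meets the lines $\ell_1,\dots,\ell_r$ only at $b_\alpha$ and $b'_\alpha$. In $N=M\times U$ consider
$$\cG=\{\Gamma_i\times\ell_i\}_i\cup\{\Gamma_i\times\ell_\alpha\}_{\alpha=(i,j)},\qquad
\cS=\{\Gamma_i\times b_\alpha,\ \Gamma_i\times b'_\alpha\}_{\alpha=(i,j)}.$$
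These satisfy the hypotheses of Lemma~\ref{lem:blow}. Let $X$ be the resulting manifold.

By Lemma~\ref{lem:prod}~2), in a deformation of $(N,\cS,\cG)$ every member of $\cS$ and $\cG$ is a product. Fix $\alpha=(i,j)$. The two inclusions of $\Gamma_i\times b_\alpha$, together with the inclusion of $\Gamma_i\times b'_\alpha$ in $\Gamma_i\times\ell_\alpha$, force all four occurrences of $\Gamma_i$ involved to deform in the same way. The inclusion of $\Gamma_i\times b'_\alpha$ in $\Gamma_j\times\ell_j$ then gives $\Gamma_{i,A}\subset\Gamma_{j,A}$.

The remaining data are deformations of the lines $\ell_i$ and of the points $b_\alpha,b'_\alpha$ on them, since $\ell_\alpha$ is determined by its two points. These data are unobstructed and independent of $M_A$ and of the $\Gamma_{i,A}$. So $\Def(X)$ is the product of $\Def(M,\Gamma,J)$ and a smooth functor.
\end{proof}

\begin{thm}\label{thm:tool}
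For every diagram $\bD$ there are a compact connected complex manifold $X$ and a smooth morphism $\Def(X)\to\Def(\bD)$.
\end{thm}

\begin{proof}
Adding an arrow, together with a relation expressing it as a path, does not change $\Def(\bD)$. We may therefore assume that each vertex $v$ carries an identity arrow $e_v$, that every relation has the form $h=g\circ f$ for three arrows $f,g,h$, and that the list contains $f=f\circ e_v$ and $f=e_w\circ f$ for every arrow $f\colon v\to w$. The relation $e_v=e_v\circ e_v$ forces $e_v$ to remain the identity, since $e_v$ deforms to an isomorphism.

Let $\Pi$ be the product of three copies $M_v^1,M_v^2,M_v^3$ of each $M_v$, and write $z_v^i$ for the components of $z\in\Pi$. Consider the following submanifolds of $\Pi$ and inclusions:
\begin{itemize}
\item the fibres of the projections chosen as in Lemma~\ref{lem:prod}~3);
\item for each arrow $f\colon v\to w$ and $1\le i<j\le3$, the graph $\Gamma_f^{ij}=\{z: z_w^j=f(z_v^i)\}$;
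\item for each relation $h=g\circ f$, the transverse intersection $\Gamma_f^{12}\cap\Gamma_g^{23}$, with its inclusions in $\Gamma_f^{12}$, $\Gamma_g^{23}$ and $\Gamma_h^{13}$.
\end{itemize}
We determine the deformations of this configuration. By Lemma~\ref{lem:prod}~3), $\Pi_A$ is a product of deformations $M^i_{v,A}$. The factors are well defined, because by Lemma~\ref{lem:prod}~1) an isomorphism of deformations between two such products is a product. By Lemma~\ref{lem:prod}~2), the chosen fibres deform to fibres over points.

A deformation of $\Gamma_f^{ij}$ is the graph of a morphism from the product of the other factors to $M^j_{w,A}$. By Lemma~\ref{lem:prod}~1), it comes from a morphism $f^{ij}\colon M^i_{v,A}\to M^j_{w,A}$. The deformation of $\Gamma_f^{12}\cap\Gamma_g^{23}$ lies in the intersection of the two deformed graphs, so it is equal to that intersection. Its third inclusion says exactly that $h^{13}=g^{23}\circ f^{12}$.

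In particular the isomorphisms $e_v^{ij}$ identify the three deformations of $M_v$ compatibly, and under these identifications $f^{12}=f^{13}=f^{23}$. A deformation of the configuration is thus the same as a deformation of $\bD$ together with finitely many freely moving points. Forgetting the points is a smooth morphism to $\Def(\bD)$, and we conclude by Prop.~\ref{prop:sub}.
\end{proof}

\begin{rem}
The manifold $X$ is an iterated blow-up of a product of copies of the $M_v$ and a projective space. It is projective if all the $M_v$ are.
\end{rem}

\section{Applications to Kuranishi spaces}\label{sec:appl}

We now construct diagrams with prescribed deformations. Throughout, $B=\PP^1=\CC\cup\{\infty\}$.

\subsection{Polynomial equations}\label{sec:poly}

A \emph{marked diagram} is a diagram containing the vertices $\pt$ and $B$, the arrows $0,1,\infty\colon\pt\to B$, and further distinguished arrows $x_1,\dots,x_n\colon\pt\to B$. We call the $x_i$ the \emph{terminals}, and require their values $a_1,\dots,a_n$ to lie in $\CC$. Every deformation of $(B,0,1,\infty)$ has a unique trivialization. Hence a deformation of the diagram over $A$ determines elements $x_i\in a_i+\gm$.

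\begin{df}
A marked diagram $\bD$ \emph{realizes} a closed subgerm $Z\subset(\CC^n,a)$ if $(x_1,\dots,x_n)$ defines a smooth morphism $\Def(\bD)\to\widehat Z$.
\end{df}

\begin{lem}\label{lem:glue}
If $Z_1,Z_2\subset(\CC^n,a)$ are realizable, then so is $Z_1\cap Z_2$. If $Z$ is realizable, then so is $Z\times(\CC,b)$ for any $b$, and so is the image of $Z$ under any coordinate projection which embeds $Z$.
\end{lem}

\begin{proof}
Glue the two diagrams along $\pt$, $B$, the arrows $0,1,\infty$ and the terminals. Since the trivialization of $(B,0,1,\infty)$ is unique, a deformation of the union is a pair of deformations with the same values of the terminals. This proves the first statement. For the others, add an unused terminal, respectively stop calling some arrows terminals.
\end{proof}

\begin{lem}\label{lem:poly}
Each of the equations $x=0$, $x=1$, $x=y$, $x+y=z$ and $xy=z$ is realizable at each of its solutions.
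\end{lem}

\begin{proof}
The first three equations are relations. For the sum, add an arrow $\sigma\colon B\to B$ with the relations
$$\sigma\circ\sigma=\id,\qquad\sigma(\infty)=\infty,\qquad\sigma(0)=z,\qquad\sigma(x)=y,$$
whose undeformed value is the reflection $w\mapsto z-w$. A deformation of $\sigma$ has the form $w\mapsto cw+z$ with $c^2=1$ and $c\equiv-1$ modulo $\gm$. So $c=-1$, and the last relation reads $x+y=z$.

For the product at a solution with $x\neq0$, add an automorphism $\delta$ of $B$ with the relations
$$\delta(0)=0,\qquad\delta(\infty)=\infty,\qquad\delta(1)=x,\qquad\delta(y)=z.$$
Then $\delta(w)=xw$, and the last relation reads $xy=z$. At a solution with $x=0$, apply Lemma~\ref{lem:glue} to the system $x+1=x'$, $x'y=z'$, $z+y=z'$.
\end{proof}

\subsection{The exponential function}\label{sec:exp}

\subsubsection{Flat bundles on Blanchard's threefold}

Let $\cV=\cO_B(1)^{\oplus2}$, let $V$ be its total space, and put $\MM=H^0(B,\cV)$. In the affine coordinate $\lambda$ of $B$, an element of $\MM$ is a pair of polynomials of degree at most one. It is determined by its values in the fibres $V_0$ and $V_\infty$, and these values are arbitrary.

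Let $\Lambda$ be the free abelian group on $\gamma_1,\dots,\gamma_4$. Define $\kappa_0\colon\Lambda\to\MM$ by sending these generators to
$$(1,\lambda),\qquad(\ii,-\ii\lambda),\qquad(\lambda,-1),\qquad(\ii\lambda,\ii).$$
The combination of these sections with real coefficients $a,b,c,d$ has a coefficient matrix of determinant $a^2+b^2+c^2+d^2$. So it vanishes nowhere unless it is zero, and $\Lambda$ is a lattice in each fibre of $V$. The quotient $Y=V/\Lambda$ is a compact threefold, with a submersion $\varpi\colon Y\to B$ whose fibres are tori \cite{Bl}.

Let $H=\CC\times\CC^*$. A homomorphism $\rho_0\colon\Lambda\to H$ defines a principal $H$-bundle $\cP=(V\times H)/\Lambda$ over $Y$, where $\Lambda$ acts through $(\kappa_0,\rho_0)$.

\begin{lem}\label{lem:flat}
Every deformation of $(\varpi\colon Y\to B,\ \cP)$ over the trivial deformation of $B$ is obtained by letting $\Lambda$ act on $V\times H\times\Spec A$ through a homomorphism
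$$(\kappa,\rho)\colon\Lambda\to(\MM\times H)(A)$$
which lifts $(\kappa_0,\rho_0)$.
\end{lem}

\begin{proof}
These deformations are locally trivial. Their infinitesimal automorphisms are the $H$-invariant vector fields on $\cP$ which are vertical over $B$. Since $\Lambda$ acts on the fibres of $V\times H\to B$ by translations, these fields form the sheaf $\varpi^*\cE$, where $\cE=\cV\oplus\cO_B^{\oplus2}$. The homomorphisms $(\kappa,\rho)$ form a smooth space, and the Kodaira-Spencer map of the corresponding family is the natural map
\begin{equation}\label{eq:KS}
\Hom(\Lambda,H^0(B,\cE))\longrightarrow H^1(Y,\varpi^*\cE).
\end{equation}
By (F1) it suffices to show that this map is onto.

As $H^1(B,\cE)=0$, the Leray spectral sequence embeds the target of \eqref{eq:KS} in $H^0(B,\cE\otimes R^1\varpi_*\cO_Y)$. Since $Y$ is a family of tori, there is an exact sequence
$$0\to\cV^*\to\Hom(\Lambda,\cO_B)\to R^1\varpi_*\cO_Y\to0.$$
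Tensor it with $\cE$. The bundle $\cE\otimes\cV^*$ is a sum of copies of $\cO_B$ and $\cO_B(-1)$, so its $H^1$ vanishes. Hence the source of \eqref{eq:KS} maps onto $H^0(B,\cE\otimes R^1\varpi_*\cO_Y)$, and \eqref{eq:KS} is onto.
\end{proof}

\subsubsection{The diagram}

Fix $x_0\in\CC$. We construct a diagram with terminals $x,y$ of values $x_0,e^{x_0}$. Two rational curves meeting twice will measure the monodromy $\rho(\gamma_1)$. An elliptic curve will measure its logarithm, and a condition on tangent directions will compare the two components of this logarithm.

Let $F=B\times B$, with coordinates $(w^+,w^\times)$. The group $H$ acts on $F$ by $(a,b)\cdot(w^+,w^\times)=(w^++a,\,bw^\times)$. We identify $H$ with the open orbit of $o=(0,1)$. Put
$$\rho_0(\gamma_1)=(x_0,e^{x_0}),\qquad\rho_0(\gamma_2)=(\ii x_0,e^{\ii x_0}),\qquad\rho_0(\gamma_3)=\rho_0(\gamma_4)=o.$$
Let $Q=(V\times F)/\Lambda$, a manifold of dimension five, and let $p\colon Q\to Y$ be the projection. We write $[v,w]$ for points of $Q$ and $0_0$ for the origin of $V_0$. The diagram has four groups of arrows and relations.

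\begin{itemize}
\item[(a)] \emph{Coordinates.} By Lemma~\ref{lem:poly} we have at our disposal an arrow $\pt\to B$ whose value is $2$ in every deformation. We add $t^+(w)=w+1$ and $t^\times(w)=2w$, with the relations prescribing their values at $0,1,\infty$. We add the vertex $F$ with its two projections to $B$. Finally we add
$$t=t^+\times t^\times\colon F\to F,\qquad g=(\id,t^+)\colon B\to F,\qquad h=(x,y)\colon\pt\to F,$$
with the relations prescribing their two components. In any deformation the projections identify $F_A$ with $B_A\times B_A$, and $t$, $g$, $h$ are given by the same formulas.

\item[(b)] \emph{The bundle.} We add $\varpi\colon Y\to B$ and $p\colon Q\to Y$. We add the automorphism $\hat t[v,w]=[v,t(w)]$ of $Q$, and the embedding $\iota\colon F\to Q$, $\iota(w)=[0_0,w]$. The relations are
$$p\circ\hat t=p,\qquad\hat t\circ\iota=\iota\circ t.$$

\item[(c)] \emph{Curves.} We add the sections $s_m=[\xi_m,o]\colon B\to Q$, where
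$$\xi_1=(0,0),\qquad\xi_2=(\lambda,0),\qquad\xi_3=(0,\lambda),\qquad\xi_4=(-1,0)$$
are elements of $\MM$. The relations are
$$\varpi\circ p\circ s_m=\id,\qquad s_4(\infty)=s_1(\infty),\qquad s_4(0)=\iota(h).$$
The second holds because $\xi_4$ vanishes at $\infty$. The third holds because $\xi_4(0)=-\kappa_0(\gamma_1)(0)$. We also add the elliptic curve $E=\CC/(\ZZ+\ii\ZZ)$, its origin $0\colon\pt\to E$, and the embedding
$$j\colon E\to Q,\qquad j(\zeta)=\big[\zeta\,\kappa_0(\gamma_1)(0),\ (x_0\zeta,e^{x_0\zeta})\big].$$
It is well defined because $\kappa_0(\gamma_2)(0)=\ii\,\kappa_0(\gamma_1)(0)$.

\item[(d)] \emph{Tangent directions.} The five embedded curves
$$f_1=s_1,\qquad f_2=s_2,\qquad f_3=s_3,\qquad f_4=\iota\circ g,\qquad f_5=j$$
send $0$ to $z=[0_0,o]$. The tangent vectors of the first four are independent and span the hyperplane $dw^+=dw^\times$ of $T_zQ$. This hyperplane also contains the tangent vector of $f_5$. We add the blow-up $q\colon Q'\to Q$ at $z$ and the lifts $f'_m$ of the five curves. We add the embedding $\eta\colon\PP^3\to Q'$ of our hyperplane in the exceptional divisor, and the five points $k_m\colon\pt\to\PP^3$ given by the tangent directions. The relations are
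$$q\circ f'_m=f_m,\qquad f'_m(0)=\eta(k_m).$$
\end{itemize}

\begin{prop}\label{prop:exp}
This diagram realizes the germ of the curve $y=e^x$ at $(x_0,e^{x_0})$.
\end{prop}

\begin{proof}
Consider a deformation over $A$; we keep the same names for the deformed maps. We use two claims, which are proved below.

\begin{clm}\label{clm:bundle}
There is $(\kappa,\rho)$ as in Lemma~\ref{lem:flat} such that $Y_A$ and $Q_A$ are the corresponding quotients of $V_A$ and $V_A\times F$, the maps $\varpi$ and $p$ are the projections, and $\hat t$ is induced by $t$. Moreover $\iota(w)=[v_0,w_0\cdot w]$ for some point $(v_0,w_0)$ of $V_A\times H$.
\end{clm}

\begin{clm}\label{clm:tangent}
A deformation of {\rm(a)--(c)} extends to {\rm(d)} if and only if the five points $f_m(0)$ coincide and the tangent vector of $f_5$ lies in the $A$-module spanned by those of $f_1,\dots,f_4$. The extension is then unique up to isomorphism.
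\end{clm}

Since $B$ is simply connected, each $s_m$ lifts to the covering $V_A\times F$; we take the lift which deforms the one in (c). Its component in $F$ is constant by Lemma~\ref{lem:prod}~1). So $s_m=[\xi_m,w_m]$ with $(\xi_m,w_m)\in(\MM\times H)(A)$. This abelian group acts on $Y_A$ and $Q_A$ compatibly with $\varpi$, $p$ and $\hat t$. We may therefore assume that $\xi_1=0$ and $w_1=o$.

By Claim~\ref{clm:tangent}, the five curves pass through $z=[0_0,o]$. This gives
$$\iota(w)=[0_0,w],\qquad \xi_2(0)=\xi_3(0)=0,\qquad w_2=w_3=o.$$
The relation $s_4(\infty)=s_1(\infty)$ gives $\xi_4(\infty)=0$ and $w_4=o$. In the relation $s_4(0)=\iota(h)$, the lifts of the two sides differ by a deck transformation, which is $\gamma_1$ as one sees modulo $\gm$. Hence this relation is equivalent to
\begin{equation}\label{eq:mono}
\xi_4(0)=-\kappa(\gamma_1)(0),\qquad\rho(\gamma_1)=(x,y).
\end{equation}

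The deformation of the pointed curve $E$ is the quotient of $\CC\times\Spec A$ by $\ZZ+\tau\ZZ$, for some $\tau\in\ii+\gm$. The map $\varpi\circ p\circ j$ is constant, equal to $0$. Lift $j$ to a map $\zeta\mapsto(v(\zeta),w^+(\zeta),w^\times(\zeta))$ with values in $V_0\times H$ and value $(0_0,o)$ at the origin. The derivatives of $v$, $w^+$ and $\log w^\times$ are doubly periodic, hence constant. So
$$j(\zeta)=[\zeta u,\ (a\zeta,e^{b\zeta})]$$
for some $u\in V_0\otimes A$ and $a,b\in x_0+\gm$. This formula descends to $E_A$ exactly when
\begin{equation}\label{eq:periods}
\kappa(\gamma_1)(0)=u,\quad\kappa(\gamma_2)(0)=\tau u,\quad\rho(\gamma_1)=(a,e^b),\quad\rho(\gamma_2)=(a\tau,e^{b\tau}).
\end{equation}

The tangent vectors of $s_1,s_2,s_3$ at $z$ lie in the summand $dw^+=dw^\times=0$, and they span it because they do so modulo $\gm$. The curve $f_4$ is $w\mapsto[0_0,(w,w+1)]$. So the first four tangent vectors span the summand $dw^+=dw^\times$, and the condition in Claim~\ref{clm:tangent} reads $a=b$. Comparing \eqref{eq:mono} with \eqref{eq:periods}, we find $x=a$ and $y=e^x$.

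We have also shown that every deformation is determined, up to isomorphism, by the parameters
$$x,\quad\tau,\quad\kappa(\gamma_1),\quad\kappa(\gamma_2)(\infty),\quad\kappa(\gamma_3),\quad\kappa(\gamma_4),\quad\rho(\gamma_3),\quad\rho(\gamma_4),\quad\xi_2(\infty),\quad\xi_3(\infty).$$
Conversely, arbitrary lifts to $A$ of their undeformed values define a deformation, by the formulas above. Given a deformation over $A/I$ and a lift of $x$ to $A$, we can thus extend the deformation by lifting the other parameters. This proves smoothness.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:bundle}]
Since $H^1(F,T_F)=0$, the map $p\colon Q_A\to Y_A$ is a locally trivial bundle with fibre $F$ and structure group $\PGL_2\times\PGL_2$. In a local trivialization, $\hat t$ is a pair of elements of $\PGL_2(\cO_{Y_A})$. Applying $\operatorname{tr}^2/\det$ to these gives two global functions on $Y_A$, which are constant.

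The map $p\circ\iota$ is constant by Lemma~\ref{lem:prod}~1), so $\iota$ is an isomorphism onto a fibre of $p$. The relation $\hat t\circ\iota=\iota\circ t$ shows that the two constants are the values of $\operatorname{tr}^2/\det$ on $t^+$ and $t^\times$.

Now $t^+$ and $t^\times$ are represented by non-scalar matrices with non-zero trace. Over a local ring, a $2\times2$ matrix which is non-scalar modulo the maximal ideal has a cyclic vector, so it is determined up to conjugation by its trace and determinant. After rescaling representatives so that the traces agree, we see that $\hat t$ is locally conjugate to $t$. The centralizer of $t$ in $\PGL_2\times\PGL_2$ is $H$. Hence the local trivializations in which $\hat t$ equals $t$ form a principal $H$-bundle on $Y_A$. It deforms $\cP$, and $Q_A$ is the associated bundle with fibre $F$.

Lemma~\ref{lem:flat} now gives the first statement. The second holds because $\iota$ is an isomorphism onto a fibre and commutes with $t$.
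\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:tangent}]
Suppose that an extension is given. By Lemma~\ref{lem:blow}, $Q'_A$ is the blow-up at a point of some deformation $Q''_A$ of $Q$. The direct image of $\cO_{Q'_A}$ is $\cO_{Q''_A}$, so $q$ factors through a morphism $Q''_A\to Q_A$, which is an isomorphism. Thus $q$ is the blow-up of a point $z_A$ of $Q_A$. Let $D_A\cong\PP^4_A$ be the exceptional divisor.

The line bundle $\eta^*\cO(D_A)$ deforms $\cO_{\PP^3}(-1)$, so it has no non-zero sections. Hence $\eta$ factors through $D_A$, and identifies its source with a hyperplane of $D_A$. The relations now give $f_m(0)=z_A$ for all $m$. Since $f_m$ is an embedded curve through $z_A$, it has a unique lift to the blow-up, and $f'_m(0)$ is its tangent direction. So the five directions lie in our hyperplane. The first four are independent modulo $\gm$, so they span it.

Conversely, if the conditions of the claim hold, this description defines an extension. It also shows that the extension is unique.
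\end{proof}

\subsection{Germs defined by exponential polynomials}

Lemma~\ref{lem:poly} and Prop.~\ref{prop:exp} allow us to apply Thm.~\ref{thm:tool}, and we obtain our main result.

\begin{thm}\label{thm:main}
Let $f_1,\dots,f_r\in\ZZ[x_1,\dots,x_n,e^{x_1},\dots,e^{x_n}]$, let $a\in\CC^n$ be a common zero, and let $Z\subset(\CC^n,a)$ be the germ defined by the ideal $(f_1,\dots,f_r)$. There are a compact connected complex manifold $X$ and an integer $k\ge0$ such that
$$\Kur(X)\cong Z\times(\CC^k,0).$$
\end{thm}

\begin{proof}
Write each equation $f_i=0$ as an equality of two expressions built from $0$, $1$ and the variables by sums, products and exponentials. Introduce a new variable for every occurrence of a subexpression. We obtain a system in which each equation is one of those in Lemma~\ref{lem:poly} or Prop.~\ref{prop:exp}, and which defines a germ projecting isomorphically onto $Z$. By Lemma~\ref{lem:glue}, some marked diagram $\bD$ realizes $Z$. Thm.~\ref{thm:tool} gives smooth morphisms $\Def(X)\to\Def(\bD)\to\widehat Z$, and (F3) concludes the proof.
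\end{proof}

\subsection{Non-algebraic examples}

We call a germ \emph{algebraic} if it is isomorphic to the germ of a scheme of finite type over $\CC$ at a closed point. The following germ, and the use of its cross-ratios, are due to Whitney \cite{Wh}:
$$W=\{uv(u-v)(u-(3+z)v)(u-4e^zv)=0\}\subset(\CC^3,0).$$
We include the argument because we need it in the presence of a smooth factor.

\begin{lem}\label{lem:whitney}
The germ $W\times(\CC^k,0)$ is not algebraic for any $k\ge0$.
\end{lem}

\begin{proof}
Suppose that it is the germ of a scheme $\mathcal W$ at a point $w$. Let $\Sigma$ be the reduced singular locus of $\mathcal W$ and $\cI$ its ideal. Near $w$, the locus $\Sigma$ is $\{u=v=0\}$. So $\Sigma$ is smooth, $\cI/\cI^2$ is locally free of rank two, and the projectivized normal cone of $\Sigma$ is a subscheme of the associated $\PP^1$-bundle which is finite \'etale of degree five over $\Sigma$. These properties then hold on a Zariski neighbourhood of $w$.

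After an \'etale base change $\Sigma'\to\Sigma$, with $\Sigma'$ irreducible and $w$ in its image, the normal cone splits into five disjoint sections. Two of their cross-ratios define an algebraic morphism $\Sigma'\to\mathbb A^2$ which, near a preimage of $w$, is given by $(3+z,4e^z)$. This morphism has generic rank one, so its image lies in an algebraic curve. This contradicts the transcendence of the function $e^z$.
\end{proof}

\begin{cly}\label{cor:nonalg}
There is a compact complex manifold $X$ with the following properties.
\begin{itemize}
\item[1)] The germ $\Kur(X)$ is not algebraic, and neither is its product with any smooth germ.
\item[2)] The Kodaira-Spencer algebra of $X$ is not quasi-isomorphic to any $L_\infty$-algebra $L$ with $\dim L^1<\infty$ and only finitely many non-zero multibrackets. In particular it is not quasi-isomorphic to a finite dimensional differential graded Lie algebra.
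\end{itemize}
\end{cly}

\begin{proof}
Apply Thm.~\ref{thm:main} to $W$. Part 1) follows from Lemma~\ref{lem:whitney}.

For $L$ as in 2), the Maurer-Cartan equation defines an affine scheme of finite type. Its completion at the origin maps smoothly to the deformation functor of $L$. That functor is invariant under quasi-isomorphisms \cite{Ma}, so it would be $\Def(X)$. The completed local ring of the Maurer-Cartan scheme would then be a power series ring over that of $\Kur(X)$. By \cite{Ar}, this contradicts 1).
\end{proof}

For $c\in\CC\setminus\{0,1\}$, denote by $Z_c$ the germ at the origin of the plane curve $uv(v-u)(v-cu)=0$.

\begin{cly}\label{cor:pi}
There are a compact complex manifold $X$ and $k\ge0$ with $\Kur(X)\cong Z_\pi\times(\CC^k,0)$. The same holds with $\pi$ replaced by $e$, $\log2$ or $e^\pi$.
\end{cly}

\begin{proof}
The system $b^2+1=0$, $d=bc$, $e^d+1=0$ has a reduced isolated solution at $(b,c,d)=(\ii,\pi,\pi\ii)$. Add the equation $uv(v-u)(v-cu)=0$ and apply Thm.~\ref{thm:main}. The other three numbers are also coordinates of reduced isolated solutions of such systems.
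\end{proof}

\subsection{Germs which do not occur}

Some restriction on the equations in Thm.~\ref{thm:main} is necessary. The following is a consequence of Kuranishi's theorem.

\begin{prop}
There are only countably many $c$ for which $Z_c\times(\CC^k,0)$ is a Kuranishi space for some $k$. In particular, not every analytic germ is a Kuranishi space up to a smooth factor.
\end{prop}

\begin{proof}
Let $X$ be a manifold. Its Kuranishi family contains, up to isomorphism, every complex structure on the underlying smooth manifold which is close enough to that of $X$ \cite{Ku}. After shrinking the base, the family is versal at each of its points, by openness of versality \cite{Bi}.

There are countably many compact smooth manifolds up to diffeomorphism, and the complex structures on each of them form a separable metric space in the $C^\infty$ topology. So countably many of these families, with second countable bases $K_1,K_2,\dots$, contain every compact complex manifold as a fibre.

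If $c$ is as in the statement, versality gives $n$, $m$ and $s\in K_n$ with $(K_n,s)\cong Z_c\times(\CC^m,0)$. Every point of $K_n$ near $s$ is either smooth or has this same germ, and the tangent cone of this germ determines $c$ up to six values. The set of all such points $s$ in $K_n$ is covered by countably many of these neighbourhoods, which proves the statement.
\end{proof}

\end{document}
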